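\documentclass[oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\S{\mathbb S}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{example}{Example: the product $N\times\S^2$}

\begin{document}
\title[Spheres obstruct Anosov diffeomorphisms]{A short proof that products
with an even-dimensional sphere do not support Anosov diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gogolev and Rodriguez Hertz proved that a product of spheres with an
even-dimensional factor carries no transitive Anosov diffeomorphism, and they
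obtained similar results for sphere bundles. We give one short proof of these
theorems. It does not use transitivity, and it shows that $N\times\S^{2k}$
carries no Anosov diffeomorphism for any closed manifold $N$.
\end{abstract}
\maketitle

\section{Introduction}

A diffeomorphism $f$ of a closed Riemannian manifold $M$ of positive dimension
is \emph{Anosov} if $TM$ is the direct sum of two continuous $Df$-invariant
subbundles $E^s$ and $E^u$ such that, for some $C>0$ and $\lambda\in(0,1)$,
$$
\|Df^l|_{E^s}\|\le C\lambda^l,\qquad \|Df^{-l}|_{E^u}\|\le C\lambda^l,
\qquad l\ge0.
$$
It is \emph{transitive} if it has a dense orbit. We write $u=\dim E^u$.
Manifolds will be connected and spheres will have positive dimension. We take
diffeomorphisms to be $C^\infty$. This loses nothing, since the Anosov property
is $C^1$-open and $C^\infty$ diffeomorphisms are $C^1$-dense.

One expects that $M$ is always homeomorphic to an infranilmanifold and that $f$
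is always transitive; see~\cite{Sm}. Both statements are known when $E^s$ or
$E^u$ is a line bundle~\cite{Fr,New}, but in general it is hard to exclude even
very simple manifolds. Gogolev and Rodriguez Hertz~\cite{GRH} excluded
transitive Anosov diffeomorphisms on products of spheres with an
even-dimensional factor and on several kinds of bundles. The aim of this note is
to prove their theorems by a single short argument. The argument also removes
the transitivity hypothesis.

\begin{theorem}\label{thm_product}
For every closed manifold $N$ and every $k\ge1$, there is no Anosov
diffeomorphism of $N\times\S^{2k}$. In particular, there is none on a finite
product of spheres that has an even-dimensional factor.
\end{theorem}

\begin{theorem}\label{thm_sphere_bundle}
Let $\S^m\to E\to B$ be a smooth sphere bundle, with structure group
$\mathrm{Diff}(\S^m)$, over a closed $n$-manifold. If $m$ is even and $n<2m$, or
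if $m$ is odd and $n<m$, then there is no Anosov diffeomorphism of $E$.
\end{theorem}

\begin{theorem}\label{thm_over_sphere}
Let $F\to E\to\S^m$ be a smooth bundle whose fiber is a closed $n$-manifold. If
$m>n+1$, then there is no Anosov diffeomorphism of $E$.
\end{theorem}

\begin{theorem}\label{thm_odd}
There is no Anosov diffeomorphism of a finite product of spheres in which, for
some odd $k$, exactly one factor has dimension $k$.
\end{theorem}

\begin{theorem}\label{thm_euler}
There is no Anosov diffeomorphism of a closed simply connected manifold whose
Euler characteristic is non-zero and whose Betti numbers are at most two.
\end{theorem}

These statements contain, in order, Theorem~1.6, Theorems~1.1 and~1.2,
Theorem~1.5, Theorem~1.7 and Theorem~1.9 of~\cite{GRH}, together with
Corollaries~1.4 and~1.8 there. We do not treat the separate result
of~\cite{GRH} on highly connected $4n$-manifolds, and our method does not decide
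the case of $\S^3\times\S^3$.

\begin{example}
The whole argument can be seen in this case. Let $y$ be the cohomology class
pulled back from $\S^2$. The kernel of multiplication by $y$ equals its image.
Differentiating the relation $y^2=0$ shows that some power of $f^*$ fixes $y$.
For that power the exact sequence
$$
H^{u-2}\xrightarrow{\ y\ }H^u\xrightarrow{\ y\ }H^{u+2}
$$
is equivariant, so every eigenvalue in degree $u$ occurs in a second degree. But
an Anosov diffeomorphism expands $u$-dimensional volume faster than volume of
any other dimension. After passing to an orienting cover, this forces its
largest eigenvalue to occur in degree $u$ only.
\end{example}

The proofs in~\cite{GRH} compute Lefschetz numbers case by case, using ordered
bases and block decompositions for products, and a cochain computation with the
Thom class for bundles. They then compare the leading coefficient with the sharp
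asymptotics for periodic points of a transitive system. We need none of these
steps. From dynamics we quote only the Lefschetz formula and the fact that
periodic points grow at the rate of the entropy.

The following earlier work is closest to this note.
\begin{enumerate}
\item Shiraiwa~\cite{Sh} used the Lefschetz formula to exclude spheres and
projective spaces. The idea of showing that the class of a sphere is invariant,
and then multiplying by it, comes from~\cite{GRH}.
\item For transitive $f$ with orientable invariant bundles, Ruelle and
Sullivan~\cite{RS} constructed an eigenclass whose eigenvalue is the exponential
of the entropy. In the transitive case our Proposition~\ref{prop_gap} is not
new: it follows from Galli's estimates~\cite{Ga} for transfer operators on
anisotropic spaces of currents.
\item Our proof of that proposition combines familiar tools. Homological growth
is bounded by volume growth, as in work on the entropy conjecture~\cite{SW}.
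Volumes of graphs of iterates were used by Gromov~\cite{Gr}. Step~2 is a version
of the volume lemma of Bowen and Ruelle~\cite{BR}.
\item Treating the automorphisms of a cohomology ring as an algebraic group is
standard in rational homotopy theory~\cite{Su}. The passage to indecomposables
in the proof of Theorem~\ref{thm_odd} goes back at least to Sondow~\cite{So}.
\item Neofytidis~\cite{Neo} excluded transitive Anosov diffeomorphisms on the
product of a negatively curved manifold and a sphere.
Theorem~\ref{thm_product} answers Question~1.2 of that paper when one factor is
an even-dimensional sphere.
\end{enumerate}

\section{Periodic points and the action on cohomology}\label{sec_gap}

We begin with standard material. Let $\widehat M\to M$ be the finite cover that
corresponds to the kernel of $\pi_1(M)\to H_1(M;\Z/2)$. This subgroup is
characteristic, so an Anosov diffeomorphism of $M$ lifts to an Anosov
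diffeomorphism of $\widehat M$. Every real vector bundle over $M$ pulls back to
an orientable bundle over $\widehat M$. Thus, on replacing $M$ by $\widehat M$,
we can arrange that
\begin{equation}\label{orient}
\text{$f$ is an Anosov diffeomorphism of $M$, and $M$ and $E^u$ are orientable.}
\end{equation}

Assume~\eqref{orient}. Let $d=\dim M$ and let $h$ be the topological entropy of
$f$. Let $\rho_j$ be the spectral radius of $f^*$ on $H^j(M;\R)$, with
$\rho_j=0$ if this space is zero, and let $\rho=\max_j\rho_j\ge\rho_0=1$. Each
fixed point of $f^l$ has index $(-1)^u$ or $-(-1)^u$, according as $Df^l$
preserves or reverses the orientation of $E^u$. So the Lefschetz formula reads
$$
|\Fix(f^l)|=\Bigl|\sum_j(-1)^j\Tr\bigl((f^l)^*|_{H^j(M;\R)}\bigr)\Bigr|.
$$
Bowen's theorem (\cite{B}, or \cite[Section~18.5]{KH}) states that
$h=\limsup\frac1l\log|\Fix(f^l)|$ for every Anosov diffeomorphism, transitive or
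not. Therefore
\begin{equation}\label{lower}
e^h\le\rho.
\end{equation}

\begin{prop}\label{prop_gap}
Assume~\eqref{orient}. Then $\rho_j<\rho_u$ for all $j\ne u$.
\end{prop}

\begin{proof}
Replacing $f$ by an iterate, we may assume that $\|Df|_{E^s}\|\le1/4$ and
$\|Df^{-1}|_{E^u}\|\le1/4$. Let $\Gamma_l\subset M\times M$ be the graph of
$f^l$. Constants denoted by $C$ do not depend on $l$.

\smallskip\noindent
\emph{Step 1: if $j\ne u$, then $\rho_j^{\,l}\le C\,4^{-l}\vol\Gamma_l$.}
Let $\sigma_1\ge\dots\ge\sigma_d$ be the singular values of $Df^l$ at a point.
Then $\vol\Gamma_l=\int_MJ$, where $J=\prod_i(1+\sigma_i^2)^{1/2}$. The min-max
principle gives $\sigma_i\ge4^l$ for $i\le u$ and $\sigma_i\le4^{-l}$ for $i>u$.
The product $\sigma_1\cdots\sigma_j$ is at most $J/\sigma_u$ if $j<u$, and at
most $J\sigma_j$ if $j>u$. In both cases it is at most $4^{-l}J$.

By Poincar\'e duality, the matrix entries of $(f^l)^*$ on $H^j(M;\R)$ are
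integrals $\int_M(f^l)^*\alpha\wedge\beta$, where $\alpha$ and $\beta$ range
over fixed finite sets of closed forms of degrees $j$ and $d-j$. Each integrand
is bounded by $C\sigma_1\cdots\sigma_j$, and the claim follows.

\smallskip\noindent
\emph{Step 2: $\limsup\frac1l\log\vol\Gamma_l\le h$.}
For $v=v^s+v^u\in E^s\oplus E^u$ put $|v|=\max(\|v^s\|,\|v^u\|)$. This norm is
uniformly equivalent to the Riemannian one. The map
$f_x=\exp_{fx}^{-1}\circ f\circ\exp_x$ has derivative $Df$ at the origin. By
compactness we can fix $\varepsilon>0$, below the injectivity radius, such that
\begin{equation}\label{linear}
|f_x(w)-f_x(w')-Df(w-w')|\le\tfrac14|w-w'|
\end{equation}
for all $x$ and all $w,w'$ in the $\varepsilon$-ball of $T_xM$. Let
$$
B_l(x)=\{z:\ \mathrm{dist}(f^iz,f^ix)<\varepsilon\ \text{ for }0\le i\le l\}.
$$
By the definition of entropy, $M$ is covered by $r_l$ such sets, where
$\limsup\frac1l\log r_l\le h$. So it suffices to bound the volume of the part of
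$\Gamma_l$ over $B_l(x)$ by a constant independent of $x$ and $l$.

For $z\in B_l(x)$ put $w_i(z)=\exp_{f^ix}^{-1}(f^iz)$. Given $z,z'\in B_l(x)$,
let $v_i=w_i(z)-w_i(z')$ and $K=\max_{0\le i\le l}|v_i|$. By~\eqref{linear} we
have $|v_{i+1}-Df\,v_i|\le K/4$. Hence, for $0\le i<l$,
$$
\|v_{i+1}^s\|\le\tfrac14\|v_i^s\|+\tfrac14K\le\tfrac12K,\qquad
\|v_i^u\|\le\tfrac14\bigl(\|v_{i+1}^u\|+\tfrac14K\bigr)\le\tfrac12K.
$$
The only components not covered by these bounds are $v_0^s$ and $v_l^u$, so
$$
K=\max(\|v_0^s\|,\|v_l^u\|).
$$
Thus the point $(z,f^lz)$ is determined by the parameter
$$
\bigl(w_0^s(z),\,w_l^u(z)\bigr)\in E^s(x)\times E^u(f^lx),
$$
and depends on it in a Lipschitz way, with a uniform constant $L$. The parameter
lies in a ball of uniformly bounded radius in a $d$-dimensional Euclidean space.
An $L$-Lipschitz map multiplies $d$-dimensional Hausdorff measure by at most
$L^d$, which gives the required bound.

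\smallskip
The two steps and~\eqref{lower} give $\rho_j\le e^h/4\le\rho/4$ for all
$j\ne u$. Hence the maximum $\rho$ is attained at $j=u$ and nowhere else.
\end{proof}

\section{Proof of Theorem~\ref{thm_product}}\label{sec_acyclic}

Write $H=H^*(M;\Q)$. Automorphisms of $H$ are understood to preserve degrees and
cup products. Call a class $y\in H^m$, $m\ge1$, \emph{acyclic} if
$$
\{a\in H:\ ya=0\}=yH.
$$
For example, $y$ is acyclic if $y^2=0$ and $H$ is a free module over
$\Q[y]/(y^2)$. By the K\"unneth formula, this is the case when
$M=N\times\S^m$ and $y$ is the pullback of a generator of $H^m(\S^m;\Q)$.

\begin{lemma}\label{lemma_eigen}
Assume~\eqref{orient}. Then no acyclic class is an eigenvector of $f^*$. The
same holds for any automorphism $g$ of $H$ that has the same eigenvalues as
$f^*$ in each degree.
\end{lemma}

\begin{proof}
Suppose that $y\in H^m$ is acyclic and $gy=cy$. Then $c$ is a rational
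eigenvalue of $f^*$. Since $f^*$ is an automorphism of the integral lattice in
$H^m$, we have $c=\pm1$. So $g$ commutes up to sign with the maps in the exact
sequence
$$
H^{u-m}\xrightarrow{\ y\ }H^u\xrightarrow{\ y\ }H^{u+m}.
$$
Up to sign, every eigenvalue of $g$ on the middle term is therefore an
eigenvalue on one of the outer terms. Thus
$\rho_u\le\max(\rho_{u-m},\rho_{u+m})$, contrary to
Proposition~\ref{prop_gap}.
\end{proof}

\begin{lemma}\label{lemma_even}
Let $y$ be an acyclic class of even degree and let $g$ be an automorphism of
$H$. Then $y$ is an eigenvector of some positive power of $g$.
\end{lemma}

\begin{proof}
The automorphisms of $H\otimes\C$ form a linear algebraic group, which has
finitely many connected components. So a power of $g$ lies in the identity
component, and it is enough to show that every one-parameter subgroup
$e^{t\delta}$ preserves the line $\C y$. Differentiate the identity
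$(e^{t\delta}y)^2=0$ at $t=0$. Since $y$ has even degree, we get
$2y\cdot\delta y=0$. Acyclicity persists over $\C$, so $\delta y$ is a multiple
of $y$ by some class. This class has degree zero, and hence $\delta y\in\C y$.
\end{proof}

\begin{cor}\label{cor_obstruction}
Suppose that $y\in H^m(\widehat M;\Q)$ is acyclic, and that either $m$ is even
or $y$ spans $H^m(\widehat M;\Q)$. Then $M$ has no Anosov diffeomorphism.
\end{cor}

\begin{proof}
An Anosov diffeomorphism of $M$ lifts to $\widehat M$, and all positive iterates
of the lift satisfy~\eqref{orient}. One of these iterates has $y$ as an
eigenvector. This follows from Lemma~\ref{lemma_even} in the first case and is
obvious in the second. It contradicts Lemma~\ref{lemma_eigen}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_product}]
Since $\S^{2k}$ is simply connected, the cover $\widehat M$ of
$M=N\times\S^{2k}$ is $\widehat N\times\S^{2k}$. The class of the sphere is
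acyclic and has even degree, so Corollary~\ref{cor_obstruction} applies.
\end{proof}

\begin{remark}
A reader who wants only the transitive statements of~\cite{GRH} for even $m$ may
skip Proposition~\ref{prop_gap} and use the sharp count
$|\Fix(f^l)|=e^{lh}(1+o(1))$, as~\cite{GRH} does. This count holds for Anosov
diffeomorphisms of connected manifolds with dense periodic points
(see~\cite[Sections~18.3 and~20.1]{KH}). Transitive ones have dense periodic
points, and this property passes to iterates and to lifts to finite covers.

Let $y$ be acyclic of even degree. By Lemma~\ref{lemma_even} we may assume that
$f^*y=y$ and that $f$ preserves an orientation of $E^u$. Multiplication by $y$
identifies $H/yH$ with $yH$ equivariantly and preserves the parity of degrees.
So the Lefschetz formula gives $|\Fix(f^l)|=2\sum_\mu k_\mu\mu^l$, a finite sum
with integers $k_\mu$ independent of $l$. Hence
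$$
\sum_{l\ge1}|\Fix(f^l)|\,t^l=2\sum_\mu k_\mu\frac{\mu t}{1-\mu t}.
$$
Multiply by $1-e^ht$ and let $t$ increase to $e^{-h}$. The left side tends to
$1$ and the right side to an even integer, a contradiction. This is the factor
of two found in~\cite{GRH}.
\end{remark}

\section{Proofs of Theorems~\ref{thm_sphere_bundle},~\ref{thm_over_sphere}
and~\ref{thm_odd}}

Cohomology has rational coefficients in this section. We use the Leray--Hirsch
theorem: if some classes on the total space of a bundle restrict to a basis of
the cohomology of each fiber, then they form a basis of the cohomology of the
total space as a module over that of the base. For this theorem and for the
Gysin and Wang sequences, see~\cite{Sp}.

\begin{proof}[Proof of Theorem~\ref{thm_sphere_bundle}]
If $m=1$, then $E$ is a circle, which clearly has no Anosov diffeomorphism. Let
$m\ge2$. Then $\widehat E$ is an $\S^m$-bundle over a finite cover $B'$ of $B$,
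and its bundle $V$ of vectors tangent to the fibers is orientable.

Let $m$ be even. The Euler class $e$ of $V$ is non-zero on each fiber, because
$\chi(\S^m)=2$. So $1,e$ is a basis of $H^*(\widehat E)$ over $H^*(B')$, and
$e^2=2ae+b$ for some $a\in H^m(B')$ and $b\in H^{2m}(B')$. Put $y=e-a$. Then
$1,y$ is also a basis, and $y^2=a^2+b\in H^{2m}(B')=0$. Hence $y$ is acyclic.

Let $m$ be odd. Since $H^{m+1}(B')=0$, the Gysin sequence provides a class
$y\in H^m(\widehat E)$ that is non-zero on each fiber. Again $1,y$ is a basis,
and $y^2=0$ because $m$ is odd. So $y$ is acyclic, and it spans
$H^m(\widehat E)$ because $H^m(B')=0$.

In both cases Corollary~\ref{cor_obstruction} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_over_sphere}]
The cover $\widehat E$ is a bundle over $\S^m$ whose fiber $F'$ is a closed
connected $n$-manifold. In the Wang sequence
$$
H^j(\widehat E)\to H^j(F')\to H^{j-m+1}(F')
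$$
the last group vanishes for $j\le n$, so restriction to the fiber is onto. By
Leray--Hirsch, $H^*(\widehat E)$ is free over $H^*(\S^m)=\Q[y]/(y^2)$. Thus $y$
is acyclic. It spans $H^m(\widehat E)$ because $H^m(F')=0$, and
Corollary~\ref{cor_obstruction} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_odd}]
A finite cover of a product of spheres is a product of spheres of the same
dimensions, so we may assume~\eqref{orient}. The square-free monomials in the
classes of the factors form a basis of $H$. If $I$ is the ideal of classes of
positive degree, then $I^p$ is spanned by the monomials of length at least $p$.
So the monomials identify the algebra $\bigoplus_pI^p/I^{p+1}$ with $H$.

Since $f^*$ preserves every $I^p$, it induces an automorphism $g$ of this
algebra, with the same eigenvalues as $f^*$ in each degree. The map $g$
preserves both length and degree. The class $y$ of $\S^k$ is the only monomial
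of length one and degree $k$, so it is an eigenvector of $g$. Since $y$ is
acyclic, this contradicts Lemma~\ref{lemma_eigen}.
\end{proof}

\section{Betti numbers and the Euler class}

The last proof is that of~\cite{GRH}, with Proposition~\ref{prop_gap} in place
of the Ruelle--Sullivan classes.

\begin{proof}[Proof of Theorem~\ref{thm_euler}]
On a simply connected manifold~\eqref{orient} holds for every Anosov
diffeomorphism $f$. The Euler classes satisfy $e(E^s)\,e(E^u)=\pm e(TM)\ne0$, so
$e(E^u)$ is a non-zero element of $H^u(M;\R)$. It is an eigenvector of $f^*$
with eigenvalue $\pm1$. Since $\rho_0=\rho_d=1$, Proposition~\ref{prop_gap}
shows that $f^*$ also has an eigenvalue of modulus greater than one on
$H^u(M;\R)$. Its determinant there is $\pm1$, so it has a third eigenvalue, of
modulus less than one. Hence $b_u(M)\ge3$, contrary to the hypothesis.
\end{proof}

\end{document}
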